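# LINEAR, LOGARITHMIC AND DOUBLY LOGARITHMIC DISTANCES BETWEEN TWO SOLITARY WAVES FOR THE CUBIC NLS EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the symmetric solutions of
$$i\partial_tu+\Delta u+|u|^2u=0,\qquad x\in\mathbb R^3,$$
that stay $H^1$-close to a sum of two distant ground states for all $t\ge0$. Radiation is allowed, and no lower bound on the relative velocity is assumed. Every such solution splits into two solitary waves and a free wave. For localized data, the distance between the waves, measured in units of their width, is equivalent to
$$ct,\qquad 2\log t,\qquad\text{or}\qquad 2\log\log t .$$
In the last regime the waves turn around each other forever and drift apart because of an exponentially small loss of angular momentum. All three regimes occur for smooth compactly supported data.

## 1. INTRODUCTION

We study the focusing cubic Schrödinger equation
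$$i\partial_tu+\Delta u+|u|^2u=0,\qquad (t,x)\in[0,T)\times\mathbb R^3. \tag{NLS}$$
The Cauchy problem is locally well posed in $H^1$, and a solution can be continued as long as its $H^1$ norm is bounded [3]. The mass $\|u\|_{L^2}^2$ and the energy $\frac12\|\nabla u\|_{L^2}^2-\frac14\|u\|_{L^4}^4$ are conserved. The equation is invariant under phase shifts, Euclidean motions, Galilean boosts and the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$ in $H^1$, and let $Q_\lambda=\lambda Q(\lambda\,\cdot)$. One has $Q(x)\sim c_Q|x|^{-1}e^{-|x|}$ at infinity, and this relation can be differentiated. We set
$$c_*=8\pi c_Q^2/\|Q\|_{L^2}^2 .$$

Multi-solitary waves with distinct velocities were constructed in [5, 16, 19]. Nguyen [22] showed that the attraction between two equal waves also produces an even solution in which their distance is equivalent to $2\log t$. This raises the question of which distances are possible. We answer it for symmetric solutions of (NLS).

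### 1.1. Main result

We identify $\mathbb R^2$ with $\mathbb R^2\times\{0\}$. A function is *symmetric* if it is even and also even in $x_3$. This property is preserved by the flow. A symmetric $H^1$ solution is *$\alpha$-trapped* on an interval if, at each time of that interval,
$$\inf_{\gamma\in\mathbb R,\ z\in\mathbb R^2,\ |z|\ge1/\alpha}\big\|u(t)-e^{i\gamma}\big(Q(\cdot-z)+Q(\cdot+z)\big)\big\|_{H^1}\le\alpha .$$

**Main Theorem.** *Let $\alpha>0$ be small enough, and let $u$ be $\alpha$-trapped on $[0,\infty)$.*

**(i) Resolution.** *There exist $\lambda_\infty>0$, $v_\infty\in\mathbb R^2$, $u_+\in H^1$ and $\mathcal C^1$ functions $\gamma(t)$ and $z(t)=|z(t)|(\cos\vartheta(t),\sin\vartheta(t))$ such that $|z(t)|\to\infty$, $z(t)/t\to v_\infty$ and*
$$\Big\|u(t)-e^{i\gamma(t)}\sum_\pm e^{\pm\frac i2v_\infty\cdot(x\mp z(t))}Q_{\lambda_\infty}(x\mp z(t))-e^{it\Delta}u_+\Big\|_{H^1}\to0 .$$
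*The normalized distance $r(t)=2\lambda_\infty|z(t)|$ satisfies, for every $\epsilon>0$,*
$$\int_0^\infty\exp\big(-e^{(\frac12+\epsilon)r(t)}\big)\,dt<\infty. \tag{1.1}$$

**(ii) Classification.** *If moreover $u(0)\in W^{1,1}$, exactly one of the following holds as $t\to\infty$.*

- *(a) $v_\infty\ne0$.*
- *(b) $\vartheta(t)$ converges, and $r(t)=2\log(\lambda_\infty^2t)-\log\log t+\log c_*+o(1)$.*
- *(c) The waves spiral:*
$$r(t)=2\log\log t-4\log\log\log t+\log\frac{c_*}4+o(1),\qquad \vartheta(t)\sim\pm2\lambda_\infty^2\,\frac{t\log\log t}{\log t}.$$

**(iii) Existence.** *Each of (a), (b), (c) occurs for some $\alpha$-trapped solution with $u(0)\in\mathcal C_c^\infty$.*

**Remark 1.** Regime (b) is that of [22]. The main contributions here are the law (c) and the completeness of the list. By (1.1), the rate in (c) is essentially the slowest possible, even without localization: for every $\epsilon>0$, the set of $t\le T$ with $r(t)\le(2-\epsilon)\log\log t$ has measure at most $T^{o(1)}$. Part (ii) also shows that no power $t^\kappa$ with $0<\kappa<1$ occurs for localized data.

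**Remark 2.** Logarithmic distances were first found in the integrable case [23]. Further constructions are in [10, 17, 18]. Classification results for strongly interacting pairs of other equations are in [6, 11, 12]. They concern solutions without radiation or damped equations, and they yield logarithmic distances. For Schrödinger equations, the asymptotic stability results [24, 25] treat waves with distinct velocities.

**Remark 3.** Two waves at distance $2a$ can move on a circle with angular velocity $\Omega\simeq\sqrt{c_*}\,e^{-a}/a$. Their angular momentum is of order $\Omega a^2$, which decreases when $a$ increases. The angular mode $m$ of this motion has time frequency $1-\Omega m$, so it radiates when $m>1/\Omega$. The pair therefore loses angular momentum and expands.

This is a Fermi golden rule in the sense of [27, 28], but it acts beyond all orders in $\Omega$. An exponentially small flux also lies behind the log-log blow-up law [20]. We prove that the flux here equals $\exp(-(2+o(1))\Omega^{-1}\log\Omega^{-1})$. The lower bound comes from the positivity of all angular Fourier coefficients of the rotating profile. We obtain this positivity by a Fourier rearrangement, an idea used for ground states in [2, 13].

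**Remark 4.** The proof uses the known dispersive estimate (1.3) for the linearized flow around $Q$. Its spectral hypotheses were verified, with computer assistance, in [4, 14, 15, 21]. We make no claim about solutions that are not symmetric.

Section 2 constructs the rotating profiles and estimates their radiation. Section 3 derives modulation equations, a dispersive estimate and a Lyapunov functional for all trapped solutions. Sections 4, 5 and 6 prove (i), (ii) and (iii) respectively.

### 1.2. Notation

We write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and
$$N(u)=|u|^2u,\quad N'(u)f=2|u|^2f+u^2\bar f,\quad \Lambda=1+x\cdot\nabla,\quad \mathcal L=-\Delta+1-N'(Q).$$
The real span $\mathcal N$ of $Q,\ i\Lambda Q,\ x_jQ,\ i\partial_jQ$ is invariant under $\psi\mapsto\mathcal L(i\psi)$. There are $e_0>0$ and radial functions $Y^\pm=O(e^{-|x|})$ with $\mathcal L(iY^\pm)=\pm e_0Y^\pm$. Moreover (see [8, 26, 30]),
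$$\langle\mathcal Lf,f\rangle\gtrsim\|f\|_{H^1}^2\quad\text{if } f\perp\mathcal N,\ Y^+,\ Y^-. \tag{1.2}$$

The operator $i\mathcal L$ has no eigenvalues other than $0$ and $\pm e_0$, and its thresholds are not resonances [4, 14, 15, 21]. Let $P_c$ be its spectral projection onto the functions orthogonal to $\mathcal N$ and $Y^\pm$. By [9, 26], the flow of $\partial_tf=-i\mathcal Lf$ satisfies
$$\|e^{-it\mathcal L}P_cf\|_{L^2+L^\infty}\lesssim\langle t\rangle^{-3/2}\|f\|_{L^1\cap L^2}. \tag{1.3}$$

Set $X=W^{1,4}+W^{1,8}\subset L^\infty$ and $Y=W^{1,4/3}\cap W^{1,8/7}$. The free dispersive estimates and Hölder's inequality give
$$\|e^{it\Delta}f\|_X\lesssim k(t)\|f\|_Y,\quad k(t)=\min(|t|^{-3/4},|t|^{-9/8}),\qquad \|N(f)\|_Y\lesssim\|f\|_{H^1}^2\|f\|_X. \tag{1.4}$$

In cylindrical coordinates $(\rho,\theta,x_3)$ we write $f=\sum_mf_m(\rho,x_3)e^{im\theta}$ and $L=-i\partial_\theta$. We denote by $\mathcal S$ the class of symmetric functions whose coefficients $f_m$ are all real. Finally, $\chi$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$.

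## 2. APPROXIMATE SOLUTION

For small $\Omega>0$, set
$$n=1/\Omega,\qquad \ell=\log n,\qquad \delta_\kappa=(\ell/n)^n\ell^{-\kappa n},\qquad \delta=\delta_{0.35},\qquad \delta'=\delta_{0.7}.$$
Note that $\delta_\kappa=n^{-n(1+o(1))}$ for each $\kappa$. For $|a-\ell|\le2\log\ell$, let
$$P_+=e^{\frac i2\Omega ax_2}Q(x-ae_1),\qquad P=P_{a,\Omega}=P_+(x)+P_+(-x)\in\mathcal S .$$

We write $f=\tilde O(\Omega^j)$ if $f$ is $O(\Omega^ja^C)$. For functions of $x$, the bound is meant in the norms $\|\langle x\rangle^sf\|_{H^s}$. In this section it also applies to the derivatives of $f$ under $\partial_a$ and $\Omega\partial_\Omega$. Only finitely many derivatives and weights are needed.

### 2.1. Rotating profiles

The function $e^{it}U(\rho,\theta-\Omega t,x_3)$ solves (NLS) when $AU=N(U)$, where $A=-\Delta+1-\Omega L$. Since $A$ is not positive, we truncate it. Let
$$\rho_0=n\ell^{0.4},\qquad\alpha_m=\chi\big(2+\tfrac\ell2(\tfrac{|m|}n-1)\big),\qquad\beta_m=\chi\big(\ell^{0.9}(\tfrac{|m|}n-1)\big),$$
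$$t_m(\rho)=\Omega m\big[\alpha_m+(\beta_m-\alpha_m)\chi(\rho/\rho_0)+(1-\beta_m)\chi(\rho/n)\big].$$
Define $(\mathcal Tf)_m=t_mf_m$ and $A^\flat=-\Delta+1-\mathcal T$. Then $\mathcal T=\Omega L$ for $\rho\le n$.

The bracket is a convex combination of three cutoffs, and on the support of each of them $\Omega|m|\le(1-\ell^{-1})(1+m^2/\rho^2)$. Hence
$$q_m:=m^2/\rho^2+1-t_m\ge\ell^{-1}(1+m^2/\rho^2),\qquad A^\flat\ge\ell^{-1}(-\Delta+1). \tag{2.1}$$
On the mode $m$, the operator $A^\flat$ acts as $-\Delta+q_m$.

The operator $\mathcal T$ is built from bounded functions of $L$ and the vector field $\Omega\chi(\rho/n)L$, which has bounded coefficients. So $\mathcal T$ and its derivatives under $\Omega\partial_\Omega$ map $H^{s+1}$ to $H^s$ with norm $O(\ell^C)$. Also, $\mathcal T$ commutes with $\langle x\rangle^s$. By (2.1) and induction on $s$, the inverse $(A^\flat)^{-1}$ gains two derivatives in the weighted spaces, with norm $O(\ell^C)$.

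**Lemma 1** (Coercivity). *Let $G_1=N(P)$ and $G_2=\tanh(\rho-a)P$. For $f\in\mathcal S\cap H^1$,*
$$\langle(A^\flat-N'(P))f,f\rangle\ge c\ell^{-1}\|f\|_{H^1}^2-C\big(\langle f,G_1\rangle^2+\langle f,G_2\rangle^2\big).$$

*Proof.* Use a quadratic partition of unity in $\rho$ at scale $\sqrt n$. It commutes with $\mathcal T$ and produces an error $O(n^{-1})\|f\|_{L^2}^2$. On the outer piece, $N'(P)=O(e^{-\sqrt n})$ and (2.1) applies.

On the inner piece, $\mathcal T=O(n^{-1/2})$ as a form on $H^1$. A second localization, around each wave, reduces the claim to the coercivity of $\mathcal L$ on functions $f(y)$ with the following properties:

- $\operatorname{Re}f$ is even in $y_2$ and $y_3$, and $\operatorname{Im}f$ is odd in $y_2$;
- $f$ is orthogonal to $Q^3$ and to $\tanh(y_1)Q$.

On imaginary parts, $\mathcal L$ is nonnegative with kernel spanned by $iQ$, which is excluded by parity. On real parts, it has one negative direction and its kernel is spanned by $\nabla Q$ [30]. Since $\mathcal LQ=-2Q^3$, it is nonnegative on $\{Q^3\}^\perp$ and vanishes there only on its kernel. Parity and the last orthogonality condition exclude this kernel. □

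Let $J(r)=\int Q^3(y)Q(y+re_1)\,dy$. We have $\int Q^3e^{-y_1}=4\pi c_Q$. As in [22, Lemma 2], dominated convergence then gives $J^{(j)}(r)\sim(-1)^j4\pi c_Q^2e^{-r}/r$ for $j\le2$.

**Lemma 2** (Rotating pair). *For large $a$ there are $\Omega=\Omega(a)$ and a smooth $U=U_a\in\mathcal S$, depending smoothly on $a$, such that $A^\flat U=N(U)$, $U=P+\tilde O(\Omega^2)$ and*
$$\tfrac14\Omega^2a\|Q\|_{L^2}^2+J'(2a)=\tilde O(\Omega^3),\qquad\Omega^2a^2e^{2a}\to c_*,\qquad\Omega'/\Omega\to-1. \tag{2.2}$$

*Proof.* **step 1** Reduction. With $y=x-ae_1$, a computation gives
$$AP_+-N(P_+)=-\big(\tfrac14\Omega^2a^2+\tfrac12\Omega^2a\,y_1\big)P_+ .$$
The interaction terms in $N(P)$ are $\tilde O(\Omega^2)$, and $(A-A^\flat)P$ is smaller than any power of $\Omega$. So $A^\flat P-N(P)=\tilde O(\Omega^2)$.

Consider the form of $A^\flat-N'(P)$ on $\mathcal S\cap G_2^\perp$. It is $\gtrsim\ell^{-1}$ on the hyperplane $G_1^\perp$. It is $\le-c$ at the projection $P'=P+o(1)$ of $P$ onto $G_2^\perp$. Decompose $f=f'+sP'$ with $f'\perp G_1$, and test against $f'-sP'$. The cross terms cancel, so the form is invertible with norm $O(\ell)$. The bounds on $(A^\flat)^{-1}$ extend this to the weighted spaces.

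The contraction principle now gives $r=\tilde O(\Omega^2)$ in $\mathcal S\cap G_2^\perp$ and $\kappa\in\mathbb R$ with
$$A^\flat(P+r)-N(P+r)=\kappa G_2 .$$

**step 2** Reduced equation. Pair this identity with $Z=e^{\frac i2\Omega ay_2}\partial_1Q(y)$. We have $\langle G_2,Z\rangle\simeq-1$ and $(A^\flat-N'(P))Z=\tilde O(\Omega)$. So $r$ contributes $\tilde O(\Omega^3)$, and
$$\kappa\langle G_2,Z\rangle=\tfrac14\Omega^2a\|Q\|_{L^2}^2-3\int Q^2\partial_1Q\;Q(y+2ae_1)\,dy+\tilde O(\Omega^3)=\tfrac14\Omega^2a\|Q\|_{L^2}^2+J'(2a)+\tilde O(\Omega^3).$$
The right side changes sign in the allowed range of $a$. At any zero, its derivatives under $\partial_a$ and $\Omega\partial_\Omega$ both equal $(\frac12+o(1))\Omega^2a\|Q\|_{L^2}^2$. The implicit function theorem concludes the proof. □

From now on $\Omega=\Omega(a)$, and $N_m$ denotes the $m$-th coefficient of $N(U)$. Thus
$$(-\Delta+q_m)U_m=N_m=\sum_{m_1+m_2-m_3=m}U_{m_1}U_{m_2}U_{m_3}. \tag{2.3}$$

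### 2.2. Positivity

**Lemma 3.** *All the coefficients $U_m$ are nonnegative. For even $m\in[n,2n]$, one has $N_m\ge e^{-2m}$ on the disc $(\rho-a)^2+x_3^2\le1$.*

*Proof.* **step 1** Rearrangement. For $f$ with real coefficients, let $f^\sharp=\sum|f_m|e^{im\theta}$. This operation preserves $\|\nabla f\|_{L^2}$, $\langle A^\flat f,f\rangle$ and every integral $\int g(\rho,x_3)|f|^2$. It does not decrease $\|f\|_{L^4}^4=\|f^2\|_{L^2}^2$.

The maximizers of $\|f\|_{L^4}/\|f\|_{H^1}$ are the multiples of translates of $Q$ [3]. For $f=Q(\cdot-ae_1)$, it follows that $f^\sharp=Q(\cdot-y)$ for some $y$. Since $f^\sharp$ is largest at $\theta=0$, we have $y_2=0$ and $y_1\ge0$. Taking $g=x_3$ and $g=\rho^2$ gives $y=ae_1$. Hence $P^0=Q(\cdot-ae_1)+Q(\cdot+ae_1)$ has nonnegative coefficients.

**step 2** Positivity of $U$. We have $U-P^0=\tilde O(\Omega)$ and $\big||U_m|-P_m^0\big|\le|U_m-P^0_m|$. Together with $\|\nabla U^\sharp\|_{L^2}=\|\nabla U\|_{L^2}$, this shows that $f=U^\sharp-U$ satisfies $\|f\|_{H^1}\le\Omega^{1/2}a^C$. The invariances in step 1 give
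$$\langle f,N(U)\rangle=\langle f,A^\flat U\rangle=O(\|f\|_{H^1}^2),\qquad\langle f,\tanh(\rho-a)U\rangle=O(\|f\|_{H^1}^2).$$
The function $U$ is a critical point of $\frac12\langle A^\flat u,u\rangle-\frac14\|u\|_{L^4}^4$, and this functional is not larger at $U^\sharp$. Thus $\langle(A^\flat-N'(U))f,f\rangle\lesssim\|f\|_{H^1}^3$. Lemma 1 gives $\ell^{-1}\|f\|_{H^1}^2\lesssim\|f\|_{H^1}^3$, so $f=0$.

**step 3** Lower bound. For even $m\ge2$, let $e^{-x_m}$ be the infimum of $U_m$ on the disc of center $(a,0)$ and radius $1+1/m$. For even $m\in[0,\sqrt a]$, comparison with $P^0$ gives $U_m\gtrsim1/a$ on the disc of radius $2$.

For even $m\in(\sqrt a,2n]$, write $m=m'+m''$ with $m',m''$ even and $|m'-m''|\le2$. By step 2, $N_m\ge U_{m'}U_{m''}U_0$. We have $q_m\lesssim m^2$ on these discs. Comparing with a paraboloid on a ball of radius $1/(4m)$ in (2.3) gives
$$x_m\le x_{m'}+x_{m''}+C\log m .$$
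The bound $x_m\le m-2C\log m$ holds for $\sqrt a/3\le m\le\sqrt a$. It propagates by induction because $(m'm'')^2\ge m^3$. Finally, $N_m\ge U_0^2U_m$. □

### 2.3. Decay of the high modes

Define $h(\rho)$ by $h=0$ for $\rho\le2a$, $h'=1/\rho-1/n$ on $(2a,n)$, and $h=h_*:=h(n)$ for $\rho\ge n$. Then $e^{-h_*}\simeq\ell/n$. Let
$$b_m=e^{-|m|h(\rho)-|x|/n}\times\begin{cases}e^{-(\rho-n)_+/4}+e^{-nh_*},&|m|\le n/2,\\ 1,&|m|>n/2.\end{cases}$$
We call *band* the set of modes with $1-2/\ell\le|m|/n\le1+\ell^{-0.9}$.

**Lemma 4.** *For $|x|\ge2a$, one has $|U_m|+|N_m|\le c_mb_m$ with $\sum c_m\lesssim1$. For $m$ in the band and $\rho\ge n$,*
$$|N_m|\le C^n\delta_0e^{-|x|/n}\big(e^{-(\rho-n)/4}+n^{-n/3}\big),\qquad|U_m|\le C^n\delta_0e^{-|x|/n}\big((n/\rho)^{0.9n}+\ell^{-0.36n}\big). \tag{2.4}$$

*Proof.* **step 1** Barriers. We claim that $(-\Delta+q_m)b_m\ge b_m/(2\ell)$. Each term of $b_m$ has the form $e^{-\phi}$, so it suffices to check that $q_m+\Delta\phi-|\nabla\phi|^2\ge1/(2\ell)$.

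For $2a<\rho<n$, we have $\Delta h=-1/(n\rho)$ and $\rho^{-2}-h'^2\ge1/(n\rho)$. The expression is therefore at least
$$\frac{m^2-3|m|}{n\rho}+1-\frac{|m|}n-\frac1{n^2}\ge\frac14 .$$
For $\rho<2a$, use $q_m\ge3/4$. For $\rho>n$, use $q_m\ge1/\ell$, and $q_m\ge1/2$ when $|m|\le n/2$. The corners of $\phi$ at $\rho=2a$ and $\rho=n$ are convex, so they contribute with the right sign.

We also have $b_{m_1}b_{m_2}b_{m_3}\lesssim b_m$ whenever $m=m_1+m_2-m_3$. The only case to check is $|m|\le n/2<\min|m_j|$, and there we gain a factor $e^{-nh}$.

**step 2** Exterior problem. By Lemma 2, $\sum_m\sup_{|x|\ge2a}|U_m|\le\Omega a^C$. View (2.3) as a Dirichlet problem in $\{|x|>2a\}$. By step 1 and the maximum principle, its solution map is a contraction on the ball of radius $\Omega^{1/2}$ for the norm $\sum_m\sup|f_m|/b_m$. It is also a contraction for the unweighted norm $\sum_m\sup|f_m|$, for which the fixed point is $U$. The two fixed points coincide, which proves the first assertion.

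**step 3** The band. Here $e^{-|m|h_*}\le C^n\delta_0$. In each term of $N_m$, either some $|m_j|\le n/2$, or $\sum|m_j|\ge|m|+0.4n$. This proves the bound on $N_m$.

For $\rho\le\frac32\rho_0$ we have $q_m\ge m^2/\rho^2-\ell^{-0.9}$, and for $\rho\ge\frac32\rho_0$ we have $q_m\ge m^2/\rho^2+1/\ell$. So $e^{-|x|/n}(n/\rho)^{0.9n}$ is a barrier on $\{\rho>n\}$, in the sense of step 1. Since $e^{-(\rho-n)/4}\le C^n(n/\rho)^{0.9n}$, the maximum principle gives the bound on $U_m$. □

Interior elliptic estimates give the same bounds for $\nabla U_m$, up to powers of $\langle m\rangle$.

### 2.4. Radiation and its flux

Let $R=N(U)-AU=(\Omega L-\mathcal T)U$ and $\tau_0=\ell^{20n}$. Define
$$w=i\int_0^\infty\chi(\tau/\tau_0)e^{-i\tau A}R\,d\tau,\qquad R^{\rm out}=R-Aw=-\frac1{\tau_0}\int_0^\infty\chi'(\tau/\tau_0)e^{-i\tau A}R\,d\tau .$$
For $m>n$, set $k_m=(\Omega m-1)^{1/2}$ and
$$F_m=\frac\pi{2k_m}\int_{|\xi|=k_m}\big|\mathcal F(R_me^{im\theta})\big|^2dS,\qquad F=\sum_{m>n}F_m,$$
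where $\mathcal F$ is the unitary Fourier transform.

**Proposition 5** (Size of the radiation). *We have $w=\tilde O(n^{-n/4})$ and*
$$\|R\|_Y+\|LR\|_Y+\|w\|_X\lesssim\delta,\qquad\|Uw\|_{H^1}\lesssim\Omega\delta',\qquad\|e^{is\Delta}R^{\rm out}\|_X\lesssim\delta'\langle s\rangle^{-1.1}\ \ (s\ge0), \tag{2.5}$$
$$\langle w,iL^jR\rangle=\sum_{m>n}m^jF_m+O(\delta\delta')\ \ (j=0,1),\qquad F\ge C^{-n}\delta_{1/2}^2 . \tag{2.6}$$

*Proof.* **step 1** The residual. Modes below the band do not appear in $R$. Band modes of $R$ are supported in $\{\rho\ge\rho_0\}$, where (2.4) bounds them by $C^n\delta_{0.36}e^{-|x|/n}$. Higher modes are supported in $\{\rho\ge n\}$, and by Lemma 4 their total contribution is at most $\delta_0\exp(-n\ell^{0.1}/3)$. This gives the bounds on $R$ and $LR$.

Since also $R=\tilde O(1)$, interpolation in $x$, and in $a$ on intervals of length $1/n$, gives $R=\tilde O(n^{-n/3})$. Passing from $R$ to $w$ costs only a power of $\tau_0$, so $w=\tilde O(n^{-n/4})$.

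Up to a phase and a rotation, $e^{-i\tau A}$ equals $e^{i\tau\Delta}$. So (1.4) gives $\|w\|_X\lesssim\delta$ and $\|e^{is\Delta}R^{\rm out}\|_X\lesssim\delta(s+\tau_0)^{-9/8}$, which implies the last bound in (2.5). It also shows that $w$ is within $\delta\tau_0^{-1/8}\le\delta_2$, in $X$, of
$$w^\infty=i\int_0^\infty e^{-i\tau A}R\,d\tau .$$
Replacing $w$ by $w^\infty$ and using Plancherel's theorem gives the identity in (2.6).

**step 2** Smallness near the waves. We have $Aw^\infty=R$. So a band mode of $w^\infty$ solves $(-\Delta+m^2/\rho^2+1-\Omega m)w_m^\infty=0$ in $\{\rho<\rho_0\}$, and it vanishes as $|x_3|\to\infty$. The potential is positive in this cylinder and $\rho^{0.9n}$ is a supersolution. Hence
$$|w_m^\infty|\le C^n\delta_{0.36}(\rho/\rho_0)^{0.9n}.$$
For $\rho\le2n\ell^{0.01}$ this is at most $C^n\delta_{0.711}$, and the gradient obeys the same bound. For $\rho\ge n\ell^{0.01}$, Lemma 4 gives $|U|+|\nabla U|\le\ell^{-n}e^{-|x|/n}$. The bound on $Uw$ follows.

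**step 3** Lower bound. Choose an even $m$ with $k^2:=k_m^2\in[1/\ell,2/\ell]$. On the sphere $|\xi|=k$, the symbol of $A$ on this mode vanishes, so we may replace $R_m$ by $N_m$. Writing $\xi=(\xi',\xi_3)$, the modulus of the Fourier transform is a constant times
$$\Big|\iint N_m\,\mathsf J_m(|\xi'|\rho)\cos(\xi_3x_3)\,\rho\,d\rho\,dx_3\Big|,$$
where $\mathsf J_m$ is the Bessel function. Restrict to $|\xi_3|\le n^{-3}$.

By Lemma 3, the integrand is nonnegative for $\rho\le m/k$ and $|x_3|\le n^3$. Since $\mathsf J_m(s)\ge(s/2)^m/(2\,m!)$ for $s^2\le2m$, the disc of Lemma 3 contributes at least
$$C^{-n}(ka/m)^m\ge C^{-n}\delta_{1/2}.$$
The region $\rho\ge m/k$ contributes at most $\delta_0e^{-cn\sqrt\ell}$, by (2.4). The region $|x_3|\ge n^3$ contributes at most $e^{-n^2/2}$, by Lemma 4. Both are negligible in comparison, so $F_m\ge C^{-n}\delta_{1/2}^2$. □

## 3. MODULATION AND UNIFORM ESTIMATES

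In this section $u$ is $\alpha$-trapped on $[0,T]$, with $1\le T\le\infty$. The symbol $o(1)$ refers to $\alpha\to0$.

### 3.1. Decomposition of $u(t)$

For $p=(\gamma,\lambda,z,v)$ with $z,v\in\mathbb R^2$, let
$$[\psi](x)=e^{i\gamma+\frac i2v\cdot(x-z)}\lambda\,\psi(\lambda(x-z)),\qquad P(p)=[Q]+[Q](-\,\cdot).$$
Let $a=\lambda|z|$, let $\vartheta$ be the polar angle of $z$, and let $\mathsf R_\vartheta$ be the rotation of angle $\vartheta$ about the $x_3$ axis. The radial and tangential velocities are $(V_1,V_2)=V=\mathsf R_{-\vartheta}v/\lambda$. Set
$$V_c=a\Omega(a),\qquad W=(|V|^2+V_c^2)^{1/2},\qquad D=\min_\pm|V\mp(0,V_c)|,\qquad d=D/W .$$
Thus $d$ measures the distance to a circular orbit. Let $\chi_0=\chi(10^2d)$ and $\chi_1=\chi(10^4d)$.

With $gf(x)=e^{i\gamma}\lambda f(\lambda\mathsf R_{-\vartheta}x)$, define
$$\Psi_0=P(p)+\chi_0\,g(U_a-P_{a,\Omega}),\qquad\Psi=\Psi_0+\chi_0\,gw .$$
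On the support of $\chi_0$ we have $V_2\ne0$. We write all formulas for $V_2>0$. When $V_2<0$, the profiles of Section 2 are reflected by $x_2\mapsto-x_2$.

The implicit function theorem gives a unique $\mathcal C^1$ path $p(t)$ with
$$u=\Psi(p)+\varepsilon,\qquad\langle\varepsilon,[\psi]\rangle=0\ \ (\psi\in\mathcal N),\qquad\|\varepsilon\|_{H^1}+|\lambda-1|+|v|+1/a\lesssim\alpha .$$
The two conditions involving the direction $x_3$ hold by symmetry. We set
$$\nu=\|\varepsilon\|_X,\qquad b_\pm=\langle\varepsilon,[Y^\pm]\rangle .$$
By the Strichartz estimates, $\nu\in L^2_{\rm loc}$.

### 3.2. Control of the modulation equations

Let $\mathbf f(p)$ be the vector field
$$\dot\gamma=\lambda^2\big(1+\tfrac14|V|^2-\tfrac14\chi_0V_c^2\big),\qquad\dot\lambda=0,\qquad\dot z=v,\qquad\dot v=-\lambda^3\frac{V_c^2}a\frac z{|z|}.$$
With $\mathfrak X(u)=i\Delta u+iN(u)$, the errors of the two approximations are
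$$\Xi=\mathfrak X(\Psi)-\partial_p\Psi\cdot\mathbf f,\qquad\Xi_0=\mathfrak X(\Psi_0)-\partial_p\Psi_0\cdot\mathbf f .$$
For a large constant $C_0$, set
$$\sigma=\Omega^2a^{C_0}d+\chi_0\delta',\qquad e=\chi_0\delta'+\Omega^2a^{C_0}\nu+\nu^2,\qquad\varrho=\begin{cases}\Omega^2a^{C_0}D,&W\le\Omega^{1/2},\\ \Omega^2a\min(1,aW),&W>\Omega^{1/2}.\end{cases}$$

**Lemma 6** (Modulation equations). *We have*
$$\|\Xi-i\lambda^2\chi_0\,gR^{\rm out}\|_Y+\|\Xi_0-i\lambda^2\chi_0\,gR\|_Y\lesssim\sigma, \tag{3.1}$$
$$|\dot p-\mathbf f|+|\dot b_\pm\mp\lambda^2e_0b_\pm|+a^{-1}|\dot a-\lambda^2V_1|\lesssim\sigma+e, \tag{3.2}$$
$$|\dot v-\mathbf f_v|+\Big|\dot V_1-\lambda^2\frac{V_2^2-V_c^2}a\Big|+\Big|\dot V_2+\lambda^2\frac{V_1V_2}a\Big|\lesssim\varrho+e . \tag{3.3}$$
*In $e$, one may replace $\nu$ by $\min(\nu,\|\varepsilon\|_{H^1})$.*

*Proof.* **step 1** Size of the errors. By Galilean invariance,
$$\mathfrak X([Q])-\partial_p[Q]\cdot\mathbf f=i\lambda^2\Big[\Big(\frac{\chi_0V_c^2}4+\frac{V_c^2}{2a}\,y\cdot\frac z{|z|}\Big)Q\Big].$$
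The interaction terms are $O(e^{-2a}/a)=O(\Omega^2a)$. So $\Xi=\Xi_0=O(\Omega^2a)$ where $\chi_0=0$.

On the support of $\chi_0$, the errors $\Xi$, $\Xi_0$ and their derivatives under $\Omega\partial_V$ are $\tilde O(\Omega^2)$. If $d=0$, then $\Psi_0=gU$ and $\mathbf f$ generates the uniform rotation, so that
$$\Xi_0=i\lambda^2gR,\qquad\Xi=i\lambda^2g\big(R^{\rm out}+N(U+w)-N(U)\big).$$
Proposition 5 gives $\|N(U+w)-N(U)\|_Y\lesssim\delta'$. The mean value theorem in $V$ proves (3.1).

**step 2** The force. Repeat step 2 of Lemma 2. The relative phase of the two waves is now $e^{-iv\cdot x}=1+O(|V|(a+|y|))$. By (2.2),
$$\langle\Xi,[i\partial_jQ]\rangle=O(\Omega^2a^2|V|)+\tilde O(\Omega^3).$$
On the support of $\chi_0$, the same bound $\tilde O(\Omega^3)$ holds for the derivatives under $\Omega\partial_V$. At $d=0$ the pairing is $O(\delta')$. Together with step 1, this gives $|\langle\Xi,[i\partial_jQ]\rangle|\lesssim\varrho+\chi_0\delta'$.

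**step 3** Projections. The remainder solves
$$\partial_t\varepsilon=i\Delta\varepsilon+i\big(N(\Psi+\varepsilon)-N(\Psi)\big)+\Xi-\partial_p\Psi\cdot(\dot p-\mathbf f). \tag{3.4}$$
For $\psi\in\mathcal N$ or $\psi=Y^\pm$, it follows that
$$\tfrac d{dt}\langle\varepsilon,[\psi]\rangle=\lambda^2\langle\varepsilon,[\mathcal L(i\psi)]\rangle+\langle\Xi,[\psi]\rangle-\big(\langle\partial_p\Psi,[\psi]\rangle-\langle\varepsilon,\partial_p[\psi]\rangle\big)\cdot(\dot p-\mathbf f)+O(\Omega^2a^C\nu+\nu^2).$$
For $\psi\in\mathcal N$, the left side and the first term on the right vanish. The matrix acting on $\dot p-\mathbf f$ is a small perturbation of the usual invertible one. This proves (3.2).

In the row $\psi=i\partial_jQ$, the entries not acting on $\dot v$ are $\tilde O(\Omega^2)+O(\nu)$. So step 2 gives the bound on $\dot v$. Passing to $V$ adds an error $O(W(|\dot\lambda|+|\dot z-v|))$, which is admissible by step 1. □

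Where $\chi_0=1$, define the mass and angular momentum of the pair by
$$I_j=\langle L^j\Psi_0,2u-\Psi_0\rangle\quad(j=0,1),\qquad\mu=I_1/I_0 .$$
We have $L^j[Q]\in[\mathcal N]$, so the orthogonality conditions give
$$I_0=2\|Q\|_{L^2}^2/\lambda+\tilde O(\Omega^2),\qquad\mu=\tfrac12aV_2+\tilde O(\Omega^2). \tag{3.5}$$

**Lemma 7** (Radiation damping). *Where $\chi_0=1$,*
$$\dot I_j=-2\lambda\sum_{m>n}m^jF_m+O(\mathcal R),\qquad\dot\mu=-\frac{2\lambda}{I_0}\sum_{m>n}(m-\mu)F_m+O(\mathcal R), \tag{3.6}$$
*with $\mathcal R=a^C(\nu+\sigma)(\nu+\sigma+\delta)$.*

*Proof.* Let $\varepsilon_0=u-\Psi_0=gw+\varepsilon$. The identity $\langle L^jf,\mathfrak X(f)\rangle=0$ and its derivative at $f=\Psi_0$ give
$$\dot I_j=-2\big\langle L^j\big(\Xi_0-\partial_p\Psi_0\cdot(\dot p-\mathbf f)\big),\varepsilon_0\big\rangle+2\big\langle iL^j(-\Psi_0),N(u)-N(\Psi_0)-N'(\Psi_0)\varepsilon_0\big\rangle .$$
The main term is $-2\lambda\langle iL^jR,w\rangle$, which is given by (2.6). The other terms in the first bracket are $O(\mathcal R)$ by (2.5), (3.2) and step 1 of Lemma 6. In the second bracket, the quadratic part is bounded by
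$$a^C\|\varepsilon_0\|_X\|\Psi_0\varepsilon_0\|_{L^2}\lesssim a^C(\nu+\delta)(\nu+\sigma),$$
because $\|Uw\|_{L^2}\lesssim\delta'$ and $\Psi_0-gU=O(a^CD)$. The cubic part is $O(a^C(\nu^2+\delta^3))$. □

### 3.3. Dispersive estimate

Let
$$\varphi(t)=\|e^{it\Delta}\varepsilon(0)\|_X+\|\varepsilon(0)\|_{H^1}\mathbf 1_{[0,1]}(t).$$
The endpoint Strichartz estimate gives $\|\varphi\|_{L^2}\lesssim\|\varepsilon(0)\|_{H^1}$. If $u(0)\in W^{1,1}$, then also $\varphi(t)\lesssim t^{-9/8}$ for $t\ge1$.

Divide $[0,T]$ into consecutive unit intervals, the last one having length in $[1,2)$ if $T<\infty$. For a function $f(t)$, let $f_j$ be its $L^2$ norm on the $j$-th interval.

**Proposition 8.** *We have*
$$\nu_j\lesssim\sum_{j'}\langle j-j'\rangle^{-1.1}(\sigma_{j'}+\varphi_{j'})+\langle T-j\rangle^{-1.1}|b_+(T)|. \tag{3.7}$$
*The last term is absent if $T=\infty$.*

*Proof.* **step 1** Reduction. Write $b=|b_+|+|b_-|$. We claim that for every $\epsilon>0$ there is $C_\epsilon$ such that, for $\alpha$ small,
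$$\nu_j\le\sum_{j'\le j}\langle j-j'\rangle^{-1.1}\big(\epsilon\nu_{j'}+C_\epsilon(\sigma_{j'}+\varphi_{j'}+b_{j'})\big). \tag{3.8}$$
Assume this. By (3.2), $\dot b_\pm=\pm\lambda^2e_0b_\pm+O(\sigma+\alpha\nu)$. Integrate $b_-$ from $0$ and $b_+$ from $T$, and insert the result in (3.8). The convolution of $\langle\cdot\rangle^{-1.1}$ with itself is $\lesssim\langle\cdot\rangle^{-1.1}$. Choosing $\epsilon$ and then $\alpha$ small, a Neumann series gives (3.7) for finite $T$. The case $T=\infty$ follows by letting $T\to\infty$.

**step 2** Compactness. Suppose that (3.8) fails along a sequence with $\alpha\to0$ and $C_\epsilon\to\infty$. Shift time so that $j=0$, and extend all functions by zero before the initial time. Use the symmetries to normalize the first wave to $Q$ at time $0$, remove the factor $e^{it}$, and multiply $\varepsilon$ by a constant so that $\nu_0=1$. Then
$$\sum_{j\le0}\langle j\rangle^{-1.1}\nu_j\le1/\epsilon,\qquad\sum_{j\le0}\langle j\rangle^{-1.1}(\sigma_j+\varphi_j+b_j)\to0 .$$

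Write (3.4) in Duhamel form. Apart from the linear potentials of the two waves and the term $R^{\rm out}$, the source is $O(\sigma+\alpha\nu)$ in $Y$, by (1.4), (3.1) and (3.2). The term $R^{\rm out}$ is controlled by (2.5). On bounded time intervals, the potentials differ by $o(1)$ from $N'(Q)$ and $N'(Q(\cdot+2z))$, where $z$ is frozen at time $0$. So for fixed $S$, on each fixed time interval,
$$\varepsilon(t)=i\int_{-S}^te^{i(t-s)(\Delta-1)}\big(N'(Q)+N'(Q(\cdot+2z))\big)\varepsilon(s)\,ds+O(S^{-1/40})+o(1)\quad\text{in }L^2_tX. \tag{3.9}$$

By the local smoothing estimate [7], applied around each center, the integral is bounded in $L_t^\infty H^{3/2}$. It is also bounded in $H_t^1H^{-1}$. Hence a subsequence converges in $L^2_{\rm loc}H^1_{\rm loc}$ to a function $\varepsilon_\infty$.

Since $|z|\to\infty$, the contribution of the second potential converges weakly to zero. Thus
$$\varepsilon_\infty(t)=i\int_{-\infty}^te^{i(t-s)(\Delta-1)}N'(Q)\varepsilon_\infty(s)\,ds,\qquad\varepsilon_\infty(t)\perp\mathcal N,\ Y^\pm,$$
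and $\int\langle s\rangle^{-1.1}\|\varepsilon_\infty(s)\|_X\,ds<\infty$.

**step 3** Rigidity. Split $\varepsilon_\infty=\eta+\zeta$, where $\zeta$ is the part of the integral over $s<-S$. For $t>-S$,
$$\|\zeta(t)\|_{L^2+L^\infty}\lesssim\int_{-\infty}^{-S}\langle t-s\rangle^{-3/2}\|\varepsilon_\infty(s)\|_X\,ds. \tag{3.10}$$
Moreover $\partial_t\eta=-i\mathcal L\eta+iN'(Q)\zeta$ and $\eta(-S)=0$. By (1.3), $P_c\eta(t)$ obeys the bound (3.10). So does $(1-P_c)\eta(t)=-(1-P_c)\zeta(t)$. Letting $S\to\infty$ gives $\varepsilon_\infty=0$.

Consequently $N'(Q)\varepsilon\to0$ in $L^2_{\rm loc}Y$, and the same holds at the second wave by symmetry. Then (3.9) gives $1=\nu_0\lesssim S^{-1/40}+o(1)$, which is false for large $S$. □

### 3.4. Lyapunov functional

Define
$$\mathcal V=\frac{V_1(|V|^2-V_c^2)}W,\qquad G=\frac{(V_c^2+V_2^2)D^2}{aW}+\frac{V_c^2V_1^2}W,\qquad\mathcal D=G+\chi_1\delta_{2/3}^2 .$$
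We have $G\ge\Omega^2aWd^2$. If $W>\Omega^{1/2}$, then also $G\gtrsim\Omega^2a^2W$, as one sees by separating the cases $|V_1|\ge|V_2|$ and $|V_1|<|V_2|$. It follows that
$$\sigma^2\lesssim\Omega^{1/2}\mathcal D,\qquad D\varrho=o(G),\qquad\varrho\lesssim\Omega^2a,\qquad W\varrho\lesssim W^{1/2}G\ \text{ if }d\ge10^{-5}. \tag{3.11}$$

For small $s>0$, let $\tilde n(s)=1/\Omega(\tilde a)$, where $\frac12\Omega(\tilde a)\tilde a^2=s$. Set
$$\Theta(s)=\int_0^s(\log\tilde n)^{-0.32\tilde n}\,ds',\qquad\Phi=\chi_1\Theta(|\mu|).$$
The small weight in $\Theta$ is chosen to absorb the term $\delta\nu$ in (3.6).

**Proposition 9.** *We have*
$$\dot\Phi\le-\chi_1\delta_{2/3}^2+\ell^{-n/1000}(\nu^2+G),\qquad\tfrac d{dt}(\mathcal V-\Phi)\ge c\mathcal D-CW\nu^2. \tag{3.12}$$

*Proof.* **step 1** Variation of $\Phi$. On the support of $\chi_1$, (3.5) gives $|\tilde n(|\mu|)/n-1|\le0.003$. Hence
$$\ell^{-0.321n}\le\Theta'(|\mu|)\le\ell^{-0.319n}.$$
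By (2.6), the main term of (3.6) contributes at most $-\delta_0^2\ell^{-1.322n}$ to $\frac d{dt}\Theta(|\mu|)$. For the error, use
$$\ell^{-0.319n}\delta(\nu+\sigma)\le\ell^{-0.005n}(\nu+\sigma)^2+\delta_0^2\ell^{-1.333n},\qquad\sigma^2\lesssim G+\delta_0^2\ell^{-1.4n}.$$
Where $\dot\chi_1\ne0$ we have $G\gtrsim\Omega^3$, so $|\dot\chi_1|\le n^C(G+\nu^2)$. This proves the first inequality.

**step 2** Variation of $\mathcal V$. By (2.2), $V_c'=-(1+o(1))V_c$. Along the vector field $\mathbf f$ we therefore have
$$\lambda^{-2}\dot{\mathcal V}=\frac{(V_2^2-V_c^2)^2+V_1^2V_2^2-V_1^2V_c^2}{aW}+\frac{V_1^2V_c^2}W\Big(2+\frac{|V|^2-V_c^2}{W^2}+o(1)\Big)\gtrsim G .$$
Also $|\partial_V\mathcal V|\lesssim D$ and $|\partial_a\mathcal V|\lesssim V_c^2d$. By Lemma 6, the true derivative differs from this one by
$$O\big(D(\varrho+e)+aV_c^2d(\sigma+e)\big)\le o(G)+CW\nu^2+n^C\chi_0\delta'^2 .$$
Here we used (3.11) and Young's inequality. The last term is $o(\mathcal D)$. □

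We now combine (3.7), (3.11) and (3.12). Since $W\lesssim\alpha$, the term $W\nu^2$ can be absorbed. Working on $[0,t]$ with $t\ge1$, we get
$$c\int_0^t(\mathcal D+\nu^2)\le\big[\mathcal V-\Phi\big]_0^t+C\big(\|\varepsilon(0)\|_{H^1}^2+b_+(t)^2\big)\lesssim\alpha^2 . \tag{3.13}$$

For a local version, set
$$B(t)=\int_0^T\langle t-s\rangle^{-1/10}(\sigma^2+\varphi^2)\,ds+\int_t^T\varphi^2+\langle T-t\rangle^{-1}b_+(T)^2 .$$
Applying the Cauchy–Schwarz inequality in (3.7) gives, for $t\le t'$,
$$\int_t^{t'}\nu^2\lesssim\int_t^{t'}\sigma^2+B(t)+B(t'),\qquad c\int_t^{t'}(\mathcal D+\nu^2)\le\big[\mathcal V-\Phi\big]_t^{t'}+C\big(B(t)+B(t')\big). \tag{3.14}$$
If $u(0)\in W^{1,1}$, then by (3.13) and Fubini's theorem,
$$\text{the mean of }B\text{ on any interval of length }\tau\ge1\text{ is }O(\tau^{-1/10}). \tag{3.15}$$

## 4. RESOLUTION INTO TWO WAVES AND RADIATION

We prove (i). Let $T=\infty$. By (3.13), $\mathcal D$, $\nu^2$ and $\sigma^2$ are integrable. For every value of $V$ we have $\mathcal D\gtrsim\delta_{2/3}^2$. By Lemma 6, $\log a$ is uniformly Lipschitz. Hence $a(t)\to\infty$.

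Let $\varepsilon_0=u-\Psi_0$. By (1.4), (2.5) and Lemma 6,
$$\|\partial_t\varepsilon_0-i\Delta\varepsilon_0\|_Y\lesssim f:=\nu+\sigma+\chi_0\delta .$$
Since $(\chi_0\delta)^{2.1}\lesssim\mathcal D$, we have $f\in L^2+L^{2.1}$.

We use a double Duhamel argument, as in [29]. Let $\mathcal U(t)=e^{-it\Delta}\varepsilon_0(t)-\varepsilon_0(0)$. For $t'>t$,
$$|\langle\mathcal U(t),\mathcal U(t')-\mathcal U(t)\rangle_{H^1}|\lesssim\iint_{0<s<t<s'}k(s'-s)f(s)f(s')\,ds\,ds'.$$
Split the integral dyadically in $s'-s$. The part $s'-s\simeq S\ge1$ is at most
$$CS^{-\frac98+2-\frac2{2.1}}\,\|f\|^2_{(L^2+L^{2.1})(t-2S,\,t+2S)},$$
and the exponent of $S$ is negative. The part $s'-s\le1$ is at most $C\|f\|^2_{L^2(t-1,t+1)}$. By dominated convergence, the integral tends to $0$ as $t\to\infty$. Therefore, uniformly in $t'>t$,
$$\|\mathcal U(t')\|_{H^1}^2-\|\mathcal U(t)\|_{H^1}^2=\|\mathcal U(t')-\mathcal U(t)\|_{H^1}^2+o(1).$$
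The norm $\|\mathcal U(t)\|_{H^1}$ is bounded and almost nondecreasing, so it converges. The identity then shows that $\mathcal U(t)$ converges in $H^1$. Thus $u-P(p)-e^{it\Delta}u_+\to0$ in $H^1$ for some $u_+$.

Conservation of mass now shows that $\lambda(t)$ converges, and conservation of energy shows that $|v(t)|$ converges. If the latter limit is positive, then eventually $\chi_0=0$ and $G\gtrsim\Omega^2a$. By (3.3), $\dot v$ is integrable. So $v(t)$ converges in all cases, and $z(t)/t\to v_\infty$ by (3.2).

Finally, $n\simeq ae^a$ and $a=(\frac12+o(1))r$. So (1.1) follows from $\int\delta_{2/3}^2\,dt<\infty$. □

## 5. CLASSIFICATION

We prove (ii). Assume that $u(0)\in W^{1,1}$ and $v_\infty=0$. Then $W$, $\mathcal V$, $\Phi$ and $B$ tend to zero. Set
$$K(t)=\int_t^\infty\nu^2,\qquad H(t)=\int_t^\infty\mathcal D,\qquad\Sigma(t)=\int_t^\infty\sigma^2,\qquad\overline W(t)=\sup_{s\ge t}W(s).$$
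Since $|\mathcal V|\lesssim D^2$, estimates (3.12) and (3.14) give
$$H\lesssim D^2+\Phi+\overline WK,\qquad H+K\lesssim D^2+\Phi+B. \tag{5.1}$$
Estimates (3.11) and (3.7) give
$$\Sigma\lesssim\overline W^{1/2}H,\qquad K(t)\lesssim\Sigma(t/2)+t^{-1.2}\Big(1+\int_0^{t/2}\sigma\Big)^2. \tag{5.2}$$

We also use the reduced energy
$$\mathcal E=\tfrac12|V|^2-f(a),\qquad f(a)=\int_a^\infty\frac{V_c^2}{a'}\,da'\sim\frac{V_c^2}{2a}.$$
By Lemma 6,
$$|\dot{\mathcal E}|\lesssim W(\varrho+e)+V_c^2\sigma. \tag{5.3}$$

### 5.1. A dichotomy

We say that $t$ is a *circular time* if
$$d(t)\le10^{-5},\qquad H(t)\le\Omega(t)^{2.05},\qquad K(t)\le\Omega(t)^{1.05}.$$

**Lemma 10.** *Either there are arbitrarily large circular times, or*
$$W(t)\lesssim t^{-0.99},\qquad K(t)\lesssim t^{-1.1}. \tag{5.4}$$

*Proof.* **step 1** Choice of a time. Let $Z=\Sigma+\overline W^{1.11}$. If $t^{1.1}Z(t)$ is bounded, a dyadic decomposition shows that $\sigma$ is integrable, and (5.4) follows from (5.2).

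Otherwise, there are arbitrarily large $t_0$ at which $t^{1.1}Z(t)$ is at least $1$ and is maximal over $[0,t_0]$. For such $t_0$, we have $\int_0^{t_0}\sigma\lesssim t_0^{0.55}Z(t_0)^{1/2}$. So (5.2) gives $K(t_0/2)\lesssim Z(t_0)$.

Let $\omega=\overline W(t_0)$. By (5.1) and (5.2), $\Sigma(t_0)\lesssim\omega^{1/2}(\omega^2+\omega Z(t_0))$. Hence $Z(t_0)\lesssim\omega^{1.11}$. We obtain $t_0\gtrsim\omega^{-1.009}$ and, on $[t_0/2,\infty)$,
$$W\lesssim\omega,\qquad K\lesssim\omega^{1.11},\qquad H\lesssim\omega^2 .$$
Choose $t_*\ge t_0$ with $W(t_*)=\omega$. Let $I$ be the largest interval in $[t_0/2,\infty)$ containing $t_*$ on which $W\ge\omega^{1.01}$. Let $I'=\{t\in I:\ d\le10^{-5}\}$.

**step 2** The case $|I'|\ge\omega^{-1.5}$. Then $G(t)\lesssim\omega^{3.5}$ at some $t\in I'$. At this time, $\Omega\ge\omega^{1.011}$ and $D^2\lesssim G/\Omega\lesssim\omega^{2.4}$. By (5.1), $H(t)\lesssim\omega^{2.11}$. So $t$ is a circular time.

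**step 3** The case $|I'|<\omega^{-1.5}$ is impossible. By (5.3) and (3.11),
$$|\dot{\mathcal E}|\lesssim W^{1/2}G+W\nu^2\ \text{ on }I\setminus I',\qquad|\dot{\mathcal E}|\lesssim\omega^{3.9}+W\nu^2\ \text{ on }I'.$$
So $\mathcal E$ varies by $O(\omega^{2.11})$ on $I$. At the right endpoint of $I$ we have $W=\omega^{1.01}$. Hence $|\mathcal E|\lesssim\omega^{2.02}$ on $I$.

At times of $I$ where $W\ge\omega/2$, this forces
$$V_c\sim W,\qquad a\sim|\log\omega|,\qquad|V|^2\lesssim\omega^2/a .$$
By (3.3), as long as $W\ge\omega/2$ and over times of order $a/\omega$, the velocity $V_1$ decreases at rate $\gtrsim\omega^2/a$, up to a total error $O(\omega^{1.1})$.

Starting from $t_*$, move in the direction of time in which $V_1(t_*)$ does not make $a$ increase. During a time $a/\omega\ll t_0$, the distance $a$ stays below $a(t_*)+o(1)$, so $W\ge\omega/2$ persists. At the end, $|V_1|\gtrsim\omega$. This contradicts $|V|^2\lesssim\omega^2/a$. □

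### 5.2. The logarithmic regime

**Lemma 11.** *If (5.4) holds, then (b) holds.*

*Proof.* Lemma 6 gives
$$\int_t^\infty(\varrho+e)\lesssim t^{-1.1},\qquad\int_t^\infty(|\dot\lambda|+|\dot z-v|)\lesssim t^{-0.9},\qquad|z(t)|\lesssim t^{0.01}.$$
The quantity $z\wedge v=aV_2$ is conserved by $\mathbf f$ and tends to zero. Integrating from infinity gives $|V_2|\lesssim t^{-1.09}$. In particular $\dot\vartheta$ is integrable.

Integrating (5.3) and (3.3) from infinity gives $|\mathcal E|\lesssim t^{-2.09}$ and $V_1\ge-Ct^{-1.1}$. Hence $V_1=\sqrt{2f(a)}+O(t^{-1.04})$, and so
$$\dot a=\lambda^2\sqrt{2f(a)}+(\text{an integrable function}).$$
The integrable term changes $a$ only by $o(1)$. Since $2f(a)\sim c_*e^{-2a}/a$, integration yields $\sqrt a\,e^a\sim\sqrt{c_*}\,\lambda_\infty^2t$. Also $(\lambda-\lambda_\infty)a\to0$, so $r=2a+o(1)$. This is (b). □

### 5.3. The spiral regime

The next lemma holds for any solution of Section 3, including when $T<\infty$.

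**Lemma 12.** *Let $\Omega_0=1/n_0$ be small, and let $\tau_1=n_0^{n_0/10}$. Let $I$ be an interval of length at least $\Omega_0^{-0.98}$ on which $\Omega_0/4\le\Omega\le4\Omega_0$ and $W\le a^C\Omega_0$. Assume that*
$$\int_I\mathcal D\lesssim\Omega_0^{2.05},\qquad\int_I\nu^2\lesssim\Omega_0^{1.05}.$$
*Then $d\le\Omega_0^{0.01}$ on $I$. Moreover, $\mu$ varies by $o(\Omega_0)$ on each subinterval of length at most $\tau_1$.*

*Proof.* By Lemma 6, $d$ varies by at most $a^C\Omega_0^{0.02}$ over a time $\Omega_0^{-0.98}$. If $d\ge\Omega_0^{0.01}$ at some time, then $\int_IG\gtrsim\Omega_0^{3.02-0.98}=\Omega_0^{2.04}$, a contradiction.

By (3.6) and (2.5), the variation of $\mu$ is at most $a^C\big(\tau_1\sup\delta^2+\int_I(\nu^2+\mathcal D)\big)$. This is $o(\Omega_0)$. □

**Lemma 13.** *Suppose that $t$ is a circular time and that $\sup_{s\ge t}\Omega(s)$ is small enough, depending only on $\sup_{s\ge1}s^{9/8}\varphi(s)$. Then (c) holds.*

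*Proof.* **step 1** The motion stays circular. Let $\Omega_0=\Omega(t)$, and let $t_1$ be the first later time at which $\Omega$ equals $\Omega_0/4$ or $4\Omega_0$. By Lemma 12 and continuity, $d\le\Omega_0^{0.01}$ on $[t,t_1]$. By (3.5), $|\mu|\sim\frac12\Omega a^2$ on this interval, so Lemma 12 also gives $t_1>t+\tau_1$.

By (3.15), there is $t^*\in(t,t+\tau_1)$ with $G(t^*)+B(t^*)\lesssim\tau_1^{-1/10}$. Since $D^2\lesssim nG$ there, (5.1) gives
$$H(t^*)+K(t^*)\le(\log n_0)^{-n_0/4}.$$
So $t_1$ is again a circular time, and we can iterate. Consequently, for all large times,
$$d\to0,\qquad H+K\lesssim\Omega^{1.05},\qquad|\mu|\sim\tfrac12\Omega a^2,\qquad\log\Phi=-(0.32+o(1))\,n\log\ell. \tag{5.5}$$
The sign of $V_2$ is eventually constant. Set $\mathsf n(t)=\log t/(2\log\log t)$, so that $2\mathsf n\log\mathsf n\sim\log t$.

**step 2** Upper bound on $n$. Suppose that $n(t)\ge(1+2\epsilon)\mathsf n(t)$ for arbitrarily large $t$. Then there is an interval $[s,s']\subset[0,t]$, with $s$ large, on which $n$ goes from $(1+\epsilon)\mathsf n(t)$ to $(1+2\epsilon)\mathsf n(t)$ and stays between these values.

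On this interval $\delta^2\le t^{-1-\epsilon/2}$. By (3.6) and (5.5), $\mu$ varies by at most
$$a^C\big(t^{-\epsilon/2}+\Omega(s)^{1.05}\big)=o(\Omega(s)).$$
But (5.5) requires a variation $\gtrsim\epsilon\,\Omega(s)a^2$. Hence $n\le(1+o(1))\mathsf n$.

**step 3** Lower bound on $n$. By (3.13) and (3.15), there is $t^*\in[t/2,t]$ with $\mathcal D(t^*)\lesssim1/t$ and $B(t^*)\lesssim t^{-1/10}$. The first bound contains $\delta_{2/3}^2\lesssim1/t$, so
$$n(t^*)\ge(1-o(1))\mathsf n(t).$$
By step 2 it also gives $D(t^*)^2\le t^{-1/2}$. Then (3.12) and (5.1) yield
$$\Phi(t)+H(t)+K(t)\lesssim\Phi(t^*)+t^{-1/10}\le\exp\big(-(0.32-o(1))\,\mathsf n\log\log\mathsf n\big). \tag{5.6}$$
Comparing with (5.5) gives $n(t)\ge(1-o(1))\mathsf n(t)$. Thus $n\sim\mathsf n$.

**step 4** Conclusion. By (2.2), $a=\ell-\log\ell+\frac12\log c_*+o(1)$. By step 3, $\ell=\log\log t-\log\log\log t-\log2+o(1)$. Hence
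$$2a=2\log\log t-4\log\log\log t+\log(c_*/4)+o(1).$$

It remains to compare $2a$ with $r$. By (2.6),
$$\mathcal R\le o(F)+\ell^{0.31n}(\nu^2+\sigma^2).$$
Summing (5.6) over dyadic time intervals shows that the integral of the last term over $[t,\infty)$ is $O(\Omega(t)^2)$. The equation for $\mu$ in (3.6) then gives $\int_t^\infty F\lesssim\Omega^2a^2$. The equation for $I_0$, together with (3.5), gives $|\lambda-\lambda_\infty|\le\Omega^2a^C$. So $r=2a+o(1)$.

Finally, $\dot\vartheta=\pm(1+o(1))\lambda_\infty^2/n+O(\nu^2)$. Integrating gives the law for $\vartheta$. □

Since $\Omega(t)\to0$, Lemmas 10, 11 and 13 prove (ii).

## 6. CONSTRUCTION OF THE THREE REGIMES

We prove (iii) by a shooting argument. The unstable mode is treated as in [5, 22].

**step 1** Initial data. Fix $a_0$ large and set $\Omega_0=\Omega(a_0)$. Choose a radial $Z\in\mathcal C_c^\infty$ orthogonal to $\mathcal N$ and $Y^-$, with $\langle Z,Y^+\rangle=1$. For $\beta\in[-1,1]^2$, let $p_0$ be given by
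$$\gamma=0,\qquad\lambda=1,\qquad z=a_0e_1,\qquad V=\big(\beta_1\Omega_0^{1.1},\ V_c+\beta_1\Omega_0^{1.1}\big). \tag{6.1}$$
Take
$$u(0)=\chi\Big(\frac{|x|}{100a_0}\Big)\Big(P(p_0)+\beta_2\Omega_0^{3/2}\big([Z]+[Z](-\,\cdot)\big)\Big)\in\mathcal C_c^\infty .$$
Then $p(0)=p_0+\tilde O(\Omega_0^2)$ and $b_+(0)=\beta_2\Omega_0^{3/2}+\tilde O(\Omega_0^2)$. Also $\|\varepsilon(0)\|_{H^1\cap W^{1,1}}\lesssim\Omega_0^{3/2}$.

Let $T=T(\beta)\in[0,\infty]$ be the first time at which $|b_+|\ge\frac12\Omega_0^{3/2}$ or $a\le a_0-1$. We claim that, up to time $T$,
$$\|\varepsilon\|_{H^1}^2+|v|^2+|\lambda-1|\le\Omega_0^2a_0^C,\qquad|b_-|\lesssim\Omega_0^{3/2}. \tag{6.2}$$
Assume these bounds with an extra factor $a_0$. The bound on $b_-$ follows from (3.2). Conservation of mass gives $|\lambda-1|\lesssim\|\varepsilon\|_{L^2}^2+\tilde O(\Omega_0^2)$.

Next expand the energy plus half the mass. This functional is stationary at $\lambda=1$, and its linear term in $\varepsilon$ is $\tilde O(\Omega_0^2)$ by orthogonality. Using (1.2), localized around each wave, we get
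$$\|\varepsilon\|_{H^1}^2+|v|^2\lesssim b_+^2+b_-^2+(\lambda-1)^2+\tilde O(\Omega_0^2).$$
This closes the bootstrap and proves (6.2). In particular the solution exists and is $\alpha$-trapped up to $T$. Moreover, the errors in (3.2) are $\tilde O(\Omega_0^2)$ pointwise.

**step 2** The unstable mode. Whenever $|b_+|=\frac12\Omega_0^{3/2}$, the function $|b_+|$ is strictly increasing. Consider the two sets of parameters for which $T<\infty$, $a(T)>a_0-1$ and $\pm b_+(T)>0$. They are open and disjoint, and they contain the sides $\beta_2=\pm1$ of the square.

Their complement therefore contains a compact connected set $\mathcal K$ joining the sides $\beta_1=-1$ and $\beta_1=1$. On $\mathcal K$, either $T=\infty$ or $a(T)=a_0-1$. Let
$$\mathcal K_-=\{\beta\in\mathcal K:\ T<\infty\},\qquad\mathcal K_+=\{\beta\in\mathcal K:\ T=\infty,\ v_\infty\ne0\}.$$

**step 3** Both sets are nonempty. If $\beta\in\mathcal K$ and $\beta_1=\pm1$, then $\mathcal V(0)\simeq\Omega_0^{2.2}$. By (3.13), $\mathcal V\gtrsim\Omega_0^{2.2}$ up to time $T$. So $V_1$ keeps its sign, and $|V_1|\ge\Omega_0^{1.3}$ by (6.2). This dominates the error in the equation for $|z|$. Hence $\beta\in\mathcal K_+$ if $\beta_1=1$, and $\beta\in\mathcal K_-$ if $\beta_1=-1$. In particular (a) occurs.

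**step 4** $\mathcal K_+$ is open in $\mathcal K$. Let $\beta\in\mathcal K_+$ have limit velocity $v_\infty$, and fix a large time $t$. Consider the solution for a nearby parameter in $\mathcal K$. Let $[t,t')$ be the maximal interval on which its velocity satisfies $|v-v_\infty|<|v_\infty|/10$.

On this interval $a$ grows linearly, so the integral of $\Omega^2a+\sigma^2$ is as small as we wish. Since $|\dot z|$ is bounded, $\sigma$ is exponentially small within a time $c\,a(t)$ of the interval, and $T-t'\gtrsim a(t)$ if $t'<\infty$. Thus $B\lesssim a(t)^{-1/10}+t^{-1/10}$ on the interval.

By (3.14), $\int_t^{t'}\nu^2$ is small. By (3.3), $v$ stays much closer to $v_\infty$ than $|v_\infty|/10$. So $t'=\infty$, and the nearby parameter lies in $\mathcal K_+$.

**step 5** $\mathcal K_-$ is open in $\mathcal K$. It suffices to show that $\mathcal V(T)\ge\Omega_0^{2.1}$ for $\beta\in\mathcal K_-$. Indeed, this gives $|V_1(T)|\ge\Omega_0^{1.2}$, so $a$ crosses the level $a_0-1$ transversally.

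Suppose that $\mathcal V(T)<\Omega_0^{2.1}$. Then (3.13) gives $\int_0^T(\mathcal D+\nu^2)\lesssim\Omega_0^{2.1}$. Let $[t_1,T]$ be the final interval on which $a$ goes from $a_0-0.1$ to $a_0-1$. Lemma 12 applies on it. So the motion is nearly circular there, $|\mu|$ is multiplied by $e^{0.9}+o(1)$, and $T-t_1>2\tau_1$.

By (3.15), we can choose $t\in[t_1,t_1+\tau_1]$ and $t'\in[T-\tau_1,T]$ at which $G+B\lesssim\tau_1^{-1/10}$. Then (3.14) gives
$$\Phi(t')\le\Phi(t)+Cn_0\tau_1^{-1/10}.$$
On the other hand, $|\mu(t')|\ge2|\mu(t)|$ by Lemma 12. Since $\Theta$ is convex, $\Phi(t')\ge2\Phi(t)$. Finally, $\Phi(t')\ge(\log n_0)^{-n_0}\gg n_0\tau_1^{-1/10}$. These three facts are incompatible.

**step 6** Regime (c). Since $\mathcal K$ is connected, some $\beta\in\mathcal K$ lies in neither $\mathcal K_+$ nor $\mathcal K_-$. The corresponding solution is trapped on $[0,\infty)$, satisfies $v_\infty=0$, and has $\Omega\le4\Omega_0$ at all times. By (3.13), $H(0)+K(0)\lesssim\Omega_0^{2.2}$. So $0$ is a circular time, and Lemma 13 gives (c).

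**step 7** Regime (b). In (6.1), take instead $V=(\beta_1V_c,0)$. The solution is then even in $x_2$, so $V_2\equiv0$ and $\vartheta\equiv0$. Steps 1, 2 and 4 are unchanged. On $\mathcal K$, estimates (3.7), (3.11) and (3.13) give $\int_0^T\nu^2\lesssim\Omega_0^{2.4}$.

If $\beta_1=\pm1$, then as long as $|V_1|\ge\frac12V_c(a_0)$, the total change of $V_1$ is $O(\Omega_0)=o(V_c(a_0))$. So again $\beta\in\mathcal K_\pm$.

For $\beta\in\mathcal K_-$, we have $\dot V_1\le-c\,\Omega_0^2+C\nu^2$ on the interval $[t_1,T]$ of step 5. If $V_1(T)\ge-\Omega_0^{1.2}$, then integrating backwards shows that $a$ decreases by only $o(1)$ on this interval, which is false. So the crossing is transversal and $\mathcal K_-$ is open.

As in step 6, we obtain a trapped solution with $v_\infty=0$. Regime (c) is excluded because $\vartheta\equiv0$, so (b) holds by (ii). This completes the proof of the Main Theorem. □
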